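\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\newtheorem{qn}[theo]{Question}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Zh}{\widehat{\Z}}
\newcommand{\Af}{\mathbb A_f}
\newcommand{\A}{\mathbf A}
\renewcommand{\P}{\mathbf P}
\newcommand{\sO}{\mathcal O}
\newcommand{\sC}{\mathcal C}
\newcommand{\sE}{\mathcal E}
\newcommand{\sY}{\mathcal Y}
\newcommand{\Cor}{\operatorname{Cor}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Alb}{\operatorname{Alb}}
\newcommand{\tors}{\mathrm{tors}}

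\begin{document}

\title[Zero-cycles on $p$-adic K3 and abelian surfaces]{Zero-cycles on K3 surfaces and abelian surfaces over $p$-adic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a K3 surface or an abelian surface over a $p$-adic field. We prove that the torsion subgroup of $CH_0(X)$ is finite, and that the Albanese kernel is the direct sum of a finite group and a uniquely divisible group. Nothing is assumed on $p$ or on the reduction of $X$, and the $p$-primary torsion is included. Thus the structure proposed by Colliot-Th\'el\`ene, which fails for some surfaces of general type, holds for all surfaces of Kodaira dimension at most zero.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $k$ be a finite extension of $\Q_p$ and $X$ a smooth, projective, geometrically connected $k$-variety. The Chow group $CH_0(X)$ contains the group $A_0(X)$ of classes of degree zero, and the latter contains the kernel $T(X)$ of the Albanese map
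$$A_0(X)\to \Alb_X(k).$$
The target is a compact $p$-adic Lie group, so the difficulty lies in $T(X)$. In 1995, Colliot-Th\'el\`ene \cite{CT95} proposed the following two properties (see also \cite{RS}).

\medskip

\noindent (F) \emph{The torsion subgroup of $CH_0(X)$ is finite.}

\noindent (D) \emph{The group $T(X)$ is the direct sum of a finite group and a divisible group.}

\medskip

For surfaces, the earlier results closest to ours are these.
\begin{itemize}
\item Property (F) holds if $H^2(X,\sO_X)=0$; see \cite{CT93}. On the other hand, Asakura and Saito \cite{AS07} found surfaces in $\P^3$, of every degree at least $5$, for which it fails.
\item K3 surfaces and abelian surfaces lie between these two cases. Spie\ss\ \cite{Sp} proved that the prime-to-$p$ torsion is finite for a product of two elliptic curves with good reduction. Sreekantan \cite{Sr} extended his construction of higher Chow cycles to other abelian surfaces. Asakura and Sato \cite{AS13} obtained the whole of (F) for a particular elliptic K3 surface over $\Q_p$, by computing syntomic regulators.
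\item The prime-to-$p$ part of (D) goes back to Saito and Sato \cite{SS}. For products of curves, the full statement was proved under hypotheses on the reduction by Raskind and Spie\ss\ \cite{RS} and by Gazaki and Leal \cite{GL}.
\end{itemize}

We prove both properties for all K3 surfaces and all abelian surfaces.

\medskip

\noindent{\bf \textit{Theorem \ref{main}.}} {\it Let $X$ be a smooth, projective, geometrically connected surface of Kodaira dimension at most $0$ over a $p$-adic field. Then $CH_0(X)_\tors$ is finite, and $T(X)$ is the direct sum of a finite group and a uniquely divisible group.}

\medskip

In view of \cite{AS07}, property (F) therefore holds for all smooth surfaces of degree $d$ in $\P^3$ over $p$-adic fields if and only if $d\le 4$.

\medskip

The essential case is that of a K3 surface. We use no $p$-adic Hodge theory, and we treat all primes at once. A character of $CH_0(X)_\tors$ gives rise to an extension of $CH_0(X)$ by $\Zh$, which acquires a topology along each algebraic family of cycles. We split this extension rationally and continuously. A compactness argument bounds the denominators of the splitting, and so the character has finite order.

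The splitting is first built on smooth curves $C\subset X$. On a K3 surface the dimension of $|C|$ equals the genus of $C$. We deduce that a relation with \emph{profinite} coefficients among suitable points of the Jacobian becomes a relation with \emph{integer} coefficients after a small displacement of $C$, over the same field. This is a $p$-adic counterpart of the density of torsion values of a section \cite{ACZ}, which Voisin \cite{Vo} applied to Lagrangian fibrations. The archimedean counterpart of (F) is the Hodge-$\mathcal D$-conjecture, proved for general K3 and abelian surfaces by Chen and Lewis \cite{CL}.

\medskip

Here is the plan of the article.

In \S\ref{tools} we state the results that we borrow.

In \S\ref{bounded} we show that, up to a fixed multiple, $CH_0(X)$ is generated by points of bounded degree. This is the source of compactness.

In \S\ref{extension} we construct the extension and its topology.

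In \S\ref{good} we produce the curves on which relations can be approximated.

In \S\ref{splitting} we split the extension on these curves and glue the splittings.

The theorem is deduced in \S\ref{structure}.

\subsection*{Notation}
Throughout, $k$ is a finite extension of $\Q_p$, and $L,L'$ are finite extensions of $k$ inside $\bar k$. We fix an isomorphism $\bar k\simeq\C$. Sets of $L$-points carry the $p$-adic topology. Recall that $L$ has only finitely many extensions of given degree. An \'etale neighbourhood of an $L$-point comes with an $L$-point above it. We put $\Af=\Zh\otimes\Q$, with the topology for which $\Zh$ is open. A compact subset of $\Af$ lies in $\frac1m\Zh$ for some $m$. Cohomology is \'etale cohomology unless stated otherwise. The letter $X$ denotes a smooth, projective, geometrically connected surface over $k$.

\section{The tools}\label{tools}

\subsection{Suslin homology and duality}
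For a smooth $k$-scheme $S$, let $\Cor(S,X)$ be the group of finite correspondences \cite{MVW}. We view its elements as families of zero-cycles on $X$. Let $H_i(X)$ and $H_i(X,\Z/n)$ be the Suslin homology groups. One has $H_0(X)=CH_0(X)$, whence exact sequences
\begin{equation}\label{coeff}
0\to H_1(X)/n\to H_1(X,\Z/n)\to CH_0(X)[n]\to 0 .
\end{equation}

\begin{lem}\label{voev}
Suppose that the generic fibres of $\alpha\in\Cor(S,X)$ are rationally equivalent to zero. Then, Zariski locally on $S$, one has $\alpha=h(1)-h(0)$ with $h\in\Cor(S\times\A^1,X)$.
\end{lem}

This is Voevodsky's injectivity theorem for homotopy invariant presheaves with transfers \cite[Lecture 11]{MVW}, applied to correspondences modulo homotopy.

The next statement is a form of Bloch's method for torsion cycles of codimension two.

\begin{prop}\label{duality}
The evaluation pairing
$$H_1(X,\Z/n)\times H^3(X,\mu_n)\to H^2(k,\mu_n)=\Z/n$$
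has trivial left kernel. In particular $CH_0(X)[n]$ is finite.
\end{prop}

\begin{proof}
Let $M$ be the motive of $X$ with coefficients in $\Z/n$, and let $K$ be the corresponding complex of Galois modules. Since $M\simeq M^\vee(2)[4]$, the map
$$H_1(X,\Z/n)=\Hom(\Z/n[1],M)\to\Hom(\Z/n[1],K)$$
is the map from the motivic group $H^3_{\mathcal M}(X,\Z/n(2))$ to $H^3(X,\mu_n^{\otimes2})$. It is injective by the Merkurjev--Suslin theorem, in the form given in \cite{SV}. By Tate's local duality, composition is a perfect pairing between the finite groups $\Hom(\Z/n[1],K)$ and $\Hom(K,\mu_n[3])=H^3(X,\mu_n)$.
\end{proof}

\subsection{Curves on K3 surfaces}\label{K3facts}
Call a line bundle \emph{admissible} if it is the square of a very ample one. We use three facts about a complex projective K3 surface.
\begin{itemize}
\item[(K1)] It contains infinitely many rational curves \cite{CGL}. All points on rational curves are rationally equivalent to one another \cite{BV}.
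\item[(K2)] It carries a one-parameter family of integral curves of geometric genus one with non-constant modulus \cite{CG}.
\item[(K3)] Let $H$ be admissible, and let $g$ be the genus of the smooth members of $|H|$. Then $\dim|H|=g$, and the map from these members to the moduli space of curves is generically finite \cite{DH}. The monodromy on their $H^1$ is Zariski dense in $Sp_{2g}$, since the surface has $b_1=0$ \cite[4.4.1]{De80}.
\end{itemize}

\subsection{Logarithms of sections}
Let $J\to S$ be a principally polarized abelian scheme of relative dimension $g$ over a smooth connected complex variety. A \emph{generalized logarithm} of a section $s$ is a germ of section of $\Lie J$ which is the sum of a logarithm of $s$ and a $\C$-linear combination of periods. At a given point, these germs form a finite-dimensional affine space, on which $\pi_1(S)$ acts by analytic continuation.

\begin{theo}\label{transc}
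Suppose that the monodromy of $J$ is Zariski dense in $Sp_{2g}$.
\begin{itemize}
\item[(a)] If $s_1,\dots,s_r$ are $\Z$-linearly independent sections, every orbit of $\pi_1(S)$ in the space of $r$-tuples of generalized logarithms is Zariski dense.
\item[(b)] Suppose that $\dim S=g$ and that $S\to\mathcal A_g$ is generically finite. Let $s$ be a non-torsion section. For $t$ in a dense subset of $S(\C)$, some generalized logarithm of $s$ vanishes at $t$ and has invertible differential there.
\end{itemize}
\end{theo}

The hypothesis implies that $J$ has no fixed part and that its geometric generic fibre has endomorphism ring $\Z$. Part (a) then follows from Andr\'e's theorem \cite{An}, applied to $J^r$: the Zariski closure of the monodromy group contains all translations by periods.

Part (b) restates the theorem of Andr\'e, Corvaja and Zannier \cite[\S2.3]{ACZ} that the Betti map of $s$ is generically a submersion. Indeed, write $\log s=\sum\beta_j\omega_j$, with periods $\omega_j$ and real functions $\beta_j$. At a point $t$ where $(\beta_j)$ is submersive, take $\log s-\sum\beta_j(t)\omega_j$.

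\medskip

Now let $J\to S$ be an abelian scheme over a smooth $L$-variety. For $t\in S(L)$, the group $J_t(L)$ is profinite, hence a $\Zh$-module. The $p$-adic logarithm $J_t(L)\to\Lie J_t$ has finite kernel, and $\log(\lambda x)=\lambda_p\log x$ for $\lambda\in\Zh$. Over a compact subset of $S(L)$, the exponential maps a small bundle of lattices isomorphically onto an open neighbourhood of the zero section. This neighbourhood consists of subgroups of bounded index. For a section $s$, the function $\log s$ is $L$-analytic.

\begin{lem}\label{compare}
Under any embedding $L\to\C$, the Taylor series of the $p$-adic function $\log s$ at a point of $S(L)$ becomes that of a generalized logarithm of $s$.
\end{lem}

\begin{proof}
The universal vector extension $E$ of $J$ has a canonical connection, compatible with the group law, which induces the Gauss--Manin connection on $\Lie E$ \cite{MM}. Lift $s$ Zariski locally to a section $\hat s$ of $E$. Its logarithmic derivative $\nabla\hat s$ is an algebraic section of $\Omega^1_S\otimes\Lie E$, additive in $\hat s$.

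The formal exponential of $E$ is horizontal. So both the $p$-adic logarithm of $\hat s$, computed from a multiple close to the origin, and any complex logarithm satisfy $\nabla v=\nabla\hat s$. Their Taylor series differ by a horizontal section, that is, by a linear combination of periods. Project to $\Lie J$.
\end{proof}

\section{Closed points of bounded degree}\label{bounded}

\begin{prop}\label{degree}
There are integers $N,\delta\ge1$ such that $N\cdot CH_0(X)$ lies in the subgroup generated by the closed points of degree at most $\delta$.
\end{prop}

We pass a curve of complexity $O(n)$ through a point of degree $n$, and apply Weil's bounds to its reduction. This device is borrowed from Deligne's work on Frobenius traces \cite{De12}.

\begin{proof}
By de Jong \cite[Theorem 6.5]{dJ}, there is a generically finite surjection $f:Y\to X$, where $Y$ is the generic fibre of a projective, strictly semistable scheme $\sY$ over the ring of integers $O$ of a finite extension of $k$. As $f_*f^*=\deg f$, it suffices to show that $CH_0(Y)$ is generated by points of bounded degree. Degrees are now taken over $O$.

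After an unramified extension, a general linear projection gives a finite morphism $\pi:\sY\to\P^2_O$, \'etale at the generic points of the special fibre. It is flat, since both schemes are regular. Let $\Delta$ be the sum of its discriminant divisor and the line at infinity. By the moving lemma of Gabber, Liu and Lorenzini \cite[Theorem 2.3]{GLL}, a horizontal $1$-cycle on $\sY$ can be moved off any closed set which has positive codimension in both fibres. Hence $CH_0(Y)$ is generated by the closed points whose closure avoids $\pi^{-1}(\Delta)$.

Let $x$ be such a point, of degree $n$. We show that, for $n$ large, $x$ is rationally equivalent to a combination of such points of degree less than $n$. The implied constants below depend only on $\pi$.

Write the ring of integers of the residue field of $x$ as $O[\theta]$, and let $Q$ be the minimal polynomial of $\theta$. Then $\pi(x)=(P_1(\theta),P_2(\theta))$, with polynomials $P_i$ over $O$ of degree less than $n$. The pair $(P_1+Q,P_2)$ defines a morphism $\varphi:\P^1_O\to\P^2_O$ of degree $n$. Put
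$$q:\sC=\sY\times_{\P^2_O}\P^1_O\to\P^1_O .$$
This morphism is finite and flat. It is \'etale outside $\varphi^*\Delta$, a relative divisor of degree $O(n)$ disjoint from $\{Q=0\}$. The point $(x,\theta)$ is a connected component of $q^{-1}\{Q=0\}$, hence a Cartier divisor on $\sC$.

Let $\Gamma\subset\Pic\sC$ be generated by the divisors which avoid $q^{-1}\varphi^*\Delta$ and are finite \'etale of degree less than $n$ over $O$. It is enough to prove that $\Gamma=\Pic\sC$.

The special fibre $\sC_0$ is Cohen--Macaulay and generically reduced, hence reduced. Since $q_*\sO_\sC=\varphi^*\pi_*\sO_\sY$, we have $\chi(\sO_{\sC_0})=O(n)$. Each component of the normalization of $\sC_0$ thus has genus $O(n)$, and its constant field has degree at most $\deg\pi$. The discriminant lies in the conductor. So $\Pic\sC_0$ is a quotient of the product of the ray class groups of these components, for the modulus $\mathfrak m$ pulled back from $\varphi^*\Delta$.

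Each of these ray class groups is generated by points of degree $O(\log n)$. Indeed, let $\mathbb F_\rho$ be the constant field and $U$ the complement of $\mathfrak m$. By Weil, $U$ has $\rho^j+O(n\rho^{j/2})$ points over $\mathbb F_{\rho^j}$. The sum over these points of a geometrically non-trivial character of finite order is $O(n\rho^{j/2})$. For a suitable $j=O(\log n)$, a character of finite order which kills all points of degree at most $j+1$ therefore factors through the degree. It is then trivial, because $U$ has points over $\mathbb F_{\rho^j}$ and over $\mathbb F_{\rho^{j+1}}$. By Hensel's lemma, $\Gamma\to\Pic\sC_0$ is surjective for $n$ large.

It remains to treat a line bundle $\mathcal L$ on $\sC$ which is trivial on $\sC_0$. Fix $a$ such that $(\pi_*\sO_\sY)(a)$ is globally generated. Choose an \'etale divisor in $\P^1_O$ of degree at least $an$, disjoint from $\varphi^*\Delta$, whose components have degree $O(\log n)$. Let $D$ be its inverse image in $\sC$. Then $H^1(\sC_0,\sO(D_0))=0$. So the section defining $D_0$ lifts to a section of $\mathcal L(D)$. Its divisor $D'$ is flat over $O$ with special fibre $D_0$, hence \'etale. Thus $\mathcal L=\sO(D'-D)$ belongs to $\Gamma$.
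\end{proof}

\section{An extension of the Chow group}\label{extension}

In this section we fix a class $c\in H^3(X,\Zh(1))$ whose pairing $H_1(X)\to\Zh$ is zero. We identify $H^2(L,\Zh(1))$ with $\Zh$ by the local invariant. Corestriction is then the identity, and restriction is multiplication by the degree. By the projection formula, $c$ also annihilates $H_1(X_L)$ for every $L$.

\subsection{Construction}
Let $I_n^\bullet$ be the canonical flasque resolution of $\mu_n$ on smooth $k$-schemes. It is a complex of sheaves with transfers \cite[Example 6.20]{MVW}. Put $I^\bullet=\varprojlim I_n^\bullet$. This complex computes $H^*(S,\Zh(1))=\varprojlim H^*(S,\mu_n)$, since the transition maps are surjective on sections and the groups $H^*(S,\mu_n)$ are finite. Represent $c$ by a cocycle in $I^3(X)$, with images $c_n\in I^3_n(X)$.

Consider the group of pairs $(z,b)$, where $z$ is a zero-cycle on $X_L$ and $b\in I^2(L)/dI^1(L)$ satisfies $db=z^*c$. As $H^3(L,\Zh(1))=0$, it is an extension of the group of zero-cycles by $\Zh$.

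Let $h\in\Cor(\A^1_L,X)$. Since $\A^1_L$ has the cohomology of $L$, we can write $h^*c=db$, and the pair
$$r(h)=\bigl(h(1)-h(0),\ b(1)-b(0)\bigr)$$
does not depend on $b$. It is additive in $h$.

If $h(1)-h(0)=nz$, then $h$ defines a class $[h]\in H_1(X_L,\Z/n)$, and all classes arise in this way. The image of $b(1)-b(0)$ in $I^2_n(L)$ is then a cocycle. Up to a universal sign, its class is by definition the evaluation $\langle[h],c_n\rangle$. Thus, for any pair $\tilde z$ above $z$,
\begin{equation}\label{pairing}
r(h)-n\tilde z\equiv\pm\langle[h],c_n\rangle\pmod{n\Zh}.
\end{equation}
In particular $h(1)=h(0)$ implies $r(h)=0$, by our hypothesis on $c$. Dividing the group of pairs by all the $r(h)$, we obtain an exact sequence
\begin{equation}\label{ext}
0\to\Zh\to G(L)\to CH_0(X_L)\to0 .
\end{equation}
For $L\subset L'$ there is a restriction map $G(L)\to G(L')$, equal to multiplication by $[L':L]$ on $\Zh$.

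\begin{lem}\label{criterion}
Suppose that there is a homomorphism $\Psi:G(k)\to\frac1m\Zh$ which is the identity on $\Zh$. Then $mc$ annihilates $H_1(X,\Z/n)$ for all $n$.
\end{lem}

\begin{proof}
The element $\varepsilon=r(h)-n\tilde z\in\Zh$ of \eqref{pairing} equals $-n\tilde z$ in $G(k)$. Hence $m\varepsilon=-nm\Psi(\tilde z)$ lies in $n\Zh$.
\end{proof}

\subsection{Families of zero-cycles}
Let $S$ be a smooth $L$-variety and $\alpha\in\Cor(S,X)$. Put
$$G_\alpha=\{(s,\gamma)\in S(L)\times G(L)\ :\ \gamma\text{ lies above the class of }\alpha(s)\}.$$
Its fibre at $s$ is the set of $b\in I^2(L)/dI^1(L)$ with $db=\alpha(s)^*c$. The quotient of this fibre by $n\Zh$ is the analogous set for $I_n^\bullet$. So an \'etale map $S'\to S$ and a cochain $b\in I_n^2(S')$ with $db=\alpha^*c_n$ define a section of $G_\alpha/n\Zh$ over $S'(L)$.

The henselization of $S$ at an $L$-point has the cohomology of $L$. Hence such sections exist near every point, and the difference of two of them is locally constant. They make $G_\alpha/n\Zh$ a covering space of $S(L)$. We give $G_\alpha$ the inverse limit topology. Its projection to $S(L)$ is open and proper.

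\begin{lem}\label{top}
\begin{itemize}
\item[(a)] The maps between these spaces induced by morphisms $S'\to S$, by sums and differences of correspondences, and by restriction from $L$ to $L'$ are continuous.
\item[(b)] If the generic fibres of $\alpha$ and $\beta$ are rationally equivalent, then $G_\alpha=G_\beta$ as topological spaces.
\end{itemize}
\end{lem}

\begin{proof}
Part (a) follows from the definition. For (b), Lemma \ref{voev} allows us to assume that $\alpha-\beta=h(1)-h(0)$. The affine line over the henselization at an $L$-point has the cohomology of $L$. So $h^*c_n$ is a coboundary on $S'\times\A^1$, for some \'etale neighbourhood $S'$ of that point. This shows that $s\mapsto r(h_s)$ is a continuous section of $G_{\alpha-\beta}$. It is the section $s\mapsto(s,0)$, and we conclude by (a).
\end{proof}

We write $G_X(L)$ for the space attached to the projection $X_L\to X$. It consists of the pairs $(x,\gamma)$ with $x\in X(L)$ and $\gamma\in G(L)$ above $x$. It is compact.

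\subsection{Families of curves}\label{curves}
Let $\sC\to S$ be a smooth projective family of geometrically connected curves, with a section and with a morphism $\sC\to X$. Let $J\to S$ be its Jacobian. For $t\in S(L)$, put
$$G_t=\Pic(C_t)\times_{CH_0(X_L)}G(L),$$
and let $G^0_t$ be the part of degree zero. It is an extension of $J_t(L)$ by $\Zh$. Locally on $J$ there is a universal divisor. By Lemma \ref{top}, the union $G_J$ of the $G_t^0$ thus carries a well-defined topology. It is proper over $S(L)$, and the group law is continuous.

\begin{lem}\label{action}
The groups $G^0_t$ are profinite, and the resulting action $\Zh\times G_J\to G_J$ is continuous.
\end{lem}

\begin{proof}
Work over a compact open set $\Omega\subset S(L)$ on which $\Lie J$ is trivialized. For $j$ large, let $W_j=\exp(\Omega\times p^j\sO_L^g)\subset J(L)$. Fix $n$. The zero section of the covering $G_J/n\Zh$ extends to a continuous section over some $W_j$. Its defect of additivity is locally constant and vanishes along zero. So the section is additive once $j$ is increased.

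The inverse images in $G_J$ of these sections form a basis of neighbourhoods of the zero section. Each of them consists of subgroups of bounded index. Both assertions follow.
\end{proof}

\section{Approximation of relations}\label{good}

\subsection{Good parameters}
Let $J\to S$ be an abelian scheme of relative dimension $g$ over a smooth $L$-variety \emph{of the same dimension $g$}. Let $s_1,\dots,s_r$ be sections.

\begin{defi}
A point $t\in S(L)$ is \emph{good} if:
\begin{itemize}
\item[(i)] the vectors $\log s_i(t)$ span $\Lie J_t$ over $\Q_p$;
\item[(ii)] for some $\mu\in\Q_p^r$, the function $\sum\mu_i\log s_i$ vanishes at $t$ and has invertible differential there.
\end{itemize}
\end{defi}

\begin{lem}\label{approx}
Let $t$ be a good point.
\begin{itemize}
\item[(a)] There is an integer $M\ge1$ such that every $t'$ near $t$ is good and satisfies $M\cdot J_{t'}(L)\subset\sum\Zh s_i(t')$.
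\item[(b)] Let $s_0$ be a further section, and let $\lambda\in\Zh^r$ satisfy $s_0(t)=\sum\lambda_is_i(t)$. Then $(t,\lambda)$ is a limit of pairs $(t',\nu)\in S(L)\times\Z^r$ such that $s_0(t')=\sum\nu_is_i(t')$.
\end{itemize}
\end{lem}

\begin{proof}
(a) By (i), the $\Z_p$-lattice spanned by the $\log s_i(t')$ is constant near $t$, in a trivialization of $\Lie J$. The space of their $\Q_p$-linear relations varies continuously. So (i) and (ii) persist. The integer $M$ exists because, locally on $S(L)$, the logarithm has bounded image and kernel of bounded order.

(b) After scaling, the vector $\mu$ of (ii) lies in $\Z_p^r\subset\Zh^r$ and satisfies $\sum\mu_is_i(t)=0$. For $\lambda'\in\Zh^r$ put
$$F_{\lambda'}=\log s_0-\sum\lambda'_{i,p}\log s_i.$$
The determinant of $dF_{\lambda+j\mu}$ at $t$ is a non-zero polynomial in $j\in\Z_p$. Replacing $\lambda$ by $\lambda+j\mu$ with $j$ arbitrarily small, we may assume that $dF_\lambda$ is invertible at $t$.

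Let $\nu\in\Z^r$ tend to $\lambda$. By the implicit function theorem, $F_\nu$ has a zero $t'\in S(L)$ tending to $t$. The point $s_0(t')-\sum\nu_is_i(t')$ tends to the zero section and has logarithm zero. So it is eventually zero.
\end{proof}

\subsection{Marked curves on a K3 surface}
From now until the end of \S\ref{splitting}, $X$ is a K3 surface. We need many curves all of whose points are rationally equivalent. We obtain them from curves of genus one, as in \cite{Hu} and its appendix by Voisin. The search for a non-torsion section resembles that in \cite{BT}.

\begin{lem}\label{supply}
After a finite extension of $k$, there are a smooth geometrically connected curve $B$, an elliptic scheme $\sE\to B$, a non-torsion section $s$, a dominant morphism $e:\sE\to X$ and a point $b_*\in B(k)$ with the following properties. Put $e_m=e\circ(ms):B\to X$ for $m\in\Z$, and $o=e_0(b_*)$.
\begin{itemize}
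\item[(a)] The differential of $e_0$ at $b_*$ is non-zero.
\item[(b)] For all $m$, the points $e_m$ and $o$ have the same class in $CH_0(X_{k(B)})$.
\end{itemize}
\end{lem}

\begin{proof}
Work first over $\bar k$. By (K2), there are a non-isotrivial smooth family $\sE\to B$ of curves of genus one and a generically finite map $e:\sE\to X$, birational from each fibre onto its image. All but finitely many rational curves of $X$ are dominated by a curve of $\sE$, with degree at most $\deg e$. Such a curve is not a fibre. By (K1) and a base change, we get a section which dominates a rational curve $R$. Take it as the origin.

Apply the same observation to the new family. It has infinitely many multisections of gonality at most $\deg e$ which dominate rational curves. A torsion multisection of exact order $N$ dominates the modular curve $X_1(N)$, whose gonality tends to infinity with $N$ \cite{Ab}. So one of our multisections is not torsion. A second base change gives a non-torsion section $s$ which dominates a rational curve $R'$.

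Choose $b_*$ satisfying (a). Enlarge $k$ so that everything is defined over $k$, so that $R$ and $R'$ have normalization $\P^1_k$, and so that a $k$-point of the normalization of $R'$ is rationally equivalent to $o$ on $X$. The last condition can be met by (K1). Then (b) holds for $m=0,1$. The general case follows from the linear equivalence $[ms]-[0]\sim m([s]-[0])$ on the generic fibre of $\sE$.
\end{proof}

We assume from now on that these data exist over $k$.

\begin{defi}
Let $H$ be an admissible line bundle on $X_L$. A \emph{marked family} consists of an \'etale morphism from an $L$-variety $S$ to the open set of smooth members of $|H|$, and of sections $a_0,\dots,a_r$ of the universal curve over $S$ of the form
$$a_i=e_{m_i}\circ b_i,\qquad b_i:S\to B,\quad m_i\in\Z,\quad m_0=0 .$$
Its good points are those of the Jacobian with the sections $s_i=[a_i-a_0]$. A curve in $|H|(L)$ is \emph{marked}, resp.\ \emph{good}, if it is the image of an $L$-point, resp.\ a good point, of some marked family.
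\end{defi}

The definition makes sense because $\dim|H|$ is the genus $g$. By Lemma \ref{supply}(b) and Lemma \ref{voev}, each $a_i$ is rationally equivalent to $o$ at every point of $S$, including the generic points.

\subsection{Density of good curves}

\begin{prop}\label{dense}
\begin{itemize}
\item[(a)] The marked curves form an open subset of $|H|(L)$. Its closure contains every member through $o$.
\item[(b)] Let $t$ be an $L$-point of a marked family $S$. After replacing $S$ by an \'etale neighbourhood of $t$ and adding sections, the good points are dense in a neighbourhood of $t$.
\end{itemize}
\end{prop}

\begin{proof}
The incidence variety $V_m=\{(C,b):e_m(b)\in C\}$ is a projective bundle over $B_L$, smooth of dimension $g$. Its projection to $|H|$ is \'etale at $(C,b)$ exactly when $b$ is a simple zero of $e_m^*C$. For $m=0$ and $b=b_*$, this holds for a general member through $o$, and such a member is smooth. This proves (a).

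We prove (b) in three steps. Put $d=[L:\Q_p]$ and $r=dg+1$.

\smallskip
\emph{New sections.} The \'etale map $S\to|H|$ factors through $V_0$. So $b_0(t)$ is a simple zero of $e_0^*C_t$. On a small disc around $b_0(t)$, some positive multiple $m's$ is the exponential of an analytic function $v$, and then $jm's=\exp(jv)$. Thus $e_m$ tends to $e_0$, as an analytic map on this disc, when $m$ tends to $0$ in $\Zh$. By Hensel's lemma, $e_m^*C_t$ has a simple zero in $B(L)$ for all sufficiently divisible $m$.

The sections $ms$ are pairwise distinct and $e$ is generically finite. So we can choose $r$ such values of $m$ for which the closures $Z_1,\dots,Z_r$ of the $e_m(B)$ are distinct curves, all different from the closure $Z_0$ of $e_0(B)$. On a connected \'etale neighbourhood of $t$ they give new sections. A point which is good for the new sections is good for all the sections together. We may therefore forget the old ones, except $a_0$, and call the new ones $a_1,\dots,a_r$.

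\smallskip
\emph{Independence.} Suppose that $\sum n_is_i=0$, with $n_1\ne0$ say. Work over $\bar k$, with the embedding given by $H$. The curve $Z_1$ is not a line, so its dual variety is a hypersurface. By biduality, a general point of this hypersurface is a smooth member of $|H|$ which is simply tangent to $Z_1$ at one point, and is otherwise transverse to all the $Z_i$.

Let $C$ be the geometric generic member of $|H|$. Inertia along this hypersurface acts as a transposition on $C\cap Z_1$, and trivially on the other sets $C\cap Z_i$. The Galois group is transitive on $C\cap Z_1$. So we may assume that the transposition exchanges $a_1$ with a point $a_1'$. Then $n_1[a_1-a_1']=0$. This torsion point specializes to zero at a place of good reduction with residue characteristic zero. Hence it is zero, which is impossible on a curve of positive genus. So the $s_i$ are independent.

\smallskip
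\emph{A non-zero determinant.} Shrink $S$ so that $\Lie J$ is trivial and so that there are \'etale coordinates $u=(u_1,\dots,u_g)$ centred at $t$. Let $\sigma$ run through the $d$ embeddings of $L$ in $\bar k$ over $\Q_p$.

Given vectors $v_{i\sigma}$ of size $g$ and $g\times g$ matrices $D_{i\sigma}$, form the $dg\times r$ matrix with columns $(v_{i\sigma})_\sigma$. Let $\mu_1,\dots,\mu_r$ be its signed maximal minors, and put
$$\Phi=\prod_\sigma\det\Bigl(\sum_i\mu_iD_{i\sigma}\Bigr).$$
This is a polynomial with integer coefficients. Evaluate it at the conjugates of the values and of the Jacobian matrices of the $\log s_i$ at a point $t'\in S(L)$. If the result is non-zero, then $t'$ is good. Indeed, some minor is non-zero, which gives (i). The relations among the columns then form a line defined over $\Q_p$, and this line gives (ii).

Introduce independent groups of variables $u_\sigma$. Let $\ell_{i\sigma}(u_\sigma)$ be the $\sigma$-conjugate of the Taylor series of $\log s_i$ at $t$. Substituting these series and their Jacobian matrices in $\Phi$ gives a convergent power series $\phi$ in $dg$ variables. The value just considered is $\phi((\sigma u(t'))_\sigma)$. The $\sigma u$ are linear coordinates on $L^g\otimes_{\Q_p}\bar k$. So if $\phi\ne0$, this value is non-zero on a dense subset of a neighbourhood of $t$.

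Suppose that $\phi=0$, and use $\bar k\simeq\C$. By Lemma \ref{compare}, the $\ell_{i\sigma}$ are generalized logarithms on the complex varieties $S_\sigma$. These varieties are connected, since $S$ has an $L$-point. Consider all families $(\ell'_{i\sigma})$ of generalized logarithms for which $\Phi$ vanishes identically on a neighbourhood of the base point of $\prod S_\sigma$. They form a non-empty Zariski closed set, stable under $\prod\pi_1(S_\sigma)$. By (K3) and Theorem \ref{transc}(a), this set contains every family.

Now (K3), Torelli's theorem and Theorem \ref{transc}(b) provide points $t_\sigma$ near the base points, and generalized logarithms $\ell'_{r\sigma}$ which vanish at $t_\sigma$ with invertible differential. The periods span the Lie algebra. So we can choose the $\ell'_{i\sigma}$, for $i<r$, in such a way that the $dg$ columns $(\ell'_{i\sigma}(t_\sigma))_\sigma$ are independent. At $(t_\sigma)$ we then have $\mu_r\ne0$ and $\mu_i=0$ for $i<r$. Thus $\Phi\neq0$, a contradiction.
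\end{proof}

\section{Splitting the extension}\label{splitting}

We keep the K3 surface $X$, the data of Lemma \ref{supply}, and a class $c$ as in \S\ref{extension}. Fix $\tilde o\in G(k)$ above $o$. We also write $\tilde o$ for its image in $G(L)$.

\subsection{On a good curve}

\begin{lem}\label{oncurve}
Let $t$ be a good point of a marked family. There is a unique homomorphism $\psi_t:G_t\to\Af$ which is continuous on $G^0_t$, is the identity on $\Zh$, and kills all the elements $(a_i(t),\tilde o)$. Over the set of good points, the $\psi_t$ define a continuous function on $G_J$.
\end{lem}

\begin{proof}
Put $\tilde s_i(t)=(s_i(t),0)\in G_t^0$. By Lemma \ref{top}(b), these are continuous sections of $G_J$.

Let $\lambda\in\Zh^r$ satisfy $\sum\lambda_is_i(t)=0$. By Lemma \ref{approx}(b), the pair $(t,\lambda)$ is a limit of pairs $(t',\nu)$ with $\nu\in\Z^r$ and $\sum\nu_is_i(t')=0$. For these pairs $\sum\nu_i\tilde s_i(t')=(0,0)$. By Lemma \ref{action}, we get $\sum\lambda_i\tilde s_i(t)=0$.

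So the closed subgroup $\Sigma_t=\sum\Zh\tilde s_i(t)$ meets $\Zh$ trivially. By Lemma \ref{approx}(a), $\Sigma_t\oplus\Zh$ is open and of finite index in $G_t^0$. Its projection to $\Zh$ extends uniquely to a homomorphism $G_t^0\to\Af$. We extend this to $G_t$ by sending $(a_0(t),\tilde o)$ to $0$. This proves existence and uniqueness.

Take $M$ and a compact neighbourhood $\Omega$ of $t$ as in Lemma \ref{approx}(a). The set of triples $(\gamma,\lambda,\varepsilon)\in G_J|_\Omega\times\Zh^r\times\Zh$ with $M\gamma=\sum\lambda_i\tilde s_i+\varepsilon$ is compact. Its image under $(\gamma,\lambda,\varepsilon)\mapsto(\gamma,\varepsilon/M)$ is the graph of our function over $\Omega$. So the function is continuous.
\end{proof}

\subsection{On rational points}

\begin{lem}\label{indep}
Let $t$ and $t'$ be good points of two marked families $S$ and $S'$ over $L$, possibly in different linear systems. Let $(x,\gamma)\in G_X(L)$, with $x\in C_t\cap C'_{t'}$. Then $\psi_t(x,\gamma)=\psi_{t'}(x,\gamma)$.
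\end{lem}

\begin{proof}
Move $C_t$ slightly among the curves through $x$. By continuity, we may assume that the two curves are transverse at $x$. Then $x$ extends to a common section of the two families over an \'etale neighbourhood of $(t,t')$ in $S\times S'$.

The point $(t,t')$ is good for $J\times J'$ with the sections $(s_i,0)$ and $(0,s'_j)$. Apply Lemma \ref{approx} to the section $M([x-a_0],[x-a'_0])$. By continuity again, we are reduced to the case where $M[x-a_0(t)]$ is an integral combination of the $s_i(t)$, and likewise for $t'$.

In that case there are $\nu\in\Z^r$ and $\varepsilon\in\Zh$ such that
$$M(x,\gamma)-M(a_0(t),\tilde o)=\sum\nu_i\tilde s_i(t)+\varepsilon\quad\text{in }G_t .$$
Thus $M\psi_t(x,\gamma)=\varepsilon$. Projecting to $G(L)$ gives $\varepsilon=M(\gamma-\tilde o)$. This expression does not involve the curve, and the same computation applies to $t'$.
\end{proof}

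Let $U_L\subset X(L)$ be the set of points which lie on a good curve. It is non-empty by Proposition \ref{dense}. The universal curve is smooth over $X_L$. So $U_L$ is open, and the $\psi_t$ define a continuous function $\psi_L$ on the part of $G_X(L)$ above $U_L$. For $\varepsilon\in\Zh$ it satisfies $\psi_L(x,\gamma+\varepsilon)=\psi_L(x,\gamma)+\varepsilon$.

We shall twice use the following remark. An infinite set of $L$-points on a smooth curve $C$ of genus $g$ contains distinct points $y_1,\dots,y_g$ whose sum is non-special. The map $C^g\to\Pic^g_C$ is \'etale at such a tuple, and the same is true of the relative map in a family of curves.

\begin{lem}\label{extend}
\begin{itemize}
\item[(a)] The set $U_L$ is dense in $X(L)$, and $\psi_L$ extends continuously to $G_X(L)$.
\item[(b)] There is an integer $N_L\ge1$ such that $N_L(x-o)\in nA_0(X_L)$ for all $x\in X(L)$ and all $n\ge 1$.
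\end{itemize}
\end{lem}

\begin{proof}
Let $x_0\in X(L)$. For $H$ sufficiently ample, a general member $C$ through $x_0$, through $o$ and through a chosen point of $U_L$ is smooth and marked. Choose $y_1,\dots,y_g\in C(L)\cap U_L$ as in the remark. For a suitable $M\ge1$, the class $M[x_0-y_1]$ is so close to zero that
\begin{equation}\label{move}
M(x-y_1)+\sum y_i\sim\sum y_i'
\end{equation}
holds on $C$ for $x=x_0$, with points $y'_i\in U_L$ close to the $y_i$. In particular the $y'_i$ are distinct and their sum is non-special.

Let $S$ be an \'etale neighbourhood of $(C,x_0)$ in the universal curve over $|H|$, and let $x:S\to X_L$ be the tautological point. After refining $S$, the $y_i$ extend to sections. By the remark, so do the $y'_i$, in such a way that \eqref{move} holds throughout. We restrict to a neighbourhood $\Omega\subset S(L)$ of $(C,x_0)$ on which all the $y_i$ and $y_i'$ stay in $U_L$.

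(a) Let $s\in\Omega$, and take $\gamma,\gamma_i,\gamma'_i\in G(L)$ above $x(s),y_i(s),y'_i(s)$. By Lemma \ref{top}, the element
$$\varepsilon=M(\gamma-\gamma_1)+\sum\gamma_i-\sum\gamma_i'\in\Zh$$
depends continuously on these data. So does
$$\chi(s,\gamma)=\psi_L(y_1,\gamma_1)+\frac1M\Bigl(\varepsilon-\sum\psi_L(y_i,\gamma_i)+\sum\psi_L(y_i',\gamma_i')\Bigr),$$
which is independent of the $\gamma_i$ and $\gamma'_i$.

If $C_s$ is good, then $x(s)\in U_L$ and $\chi(s,\gamma)=\psi_L(x(s),\gamma)$, by Lemma \ref{oncurve}. By Proposition \ref{dense}(b), such $s$ are dense in $\Omega$, after shrinking it. By continuity, the equality holds whenever $x(s)\in U_L$. Now $x:\Omega\to X(L)$ is a submersion. Hence $U_L$ is dense near $x_0$, and composing $\chi$ with a local section of $x$ gives a continuous extension near $x_0$. These local extensions agree, by density.

(b) Let $y$ lie on a good curve $C_t$, and let $M'$ be the integer of Lemma \ref{approx}(a). Since $\Zh=\Z+n\Zh$, the class $M'[y-a_0(t)]$ lies in $\sum\Z s_i(t)+nJ_t(L)$. The $s_i(t)$ vanish in $CH_0(X_L)$. So $M'(y-o)\in nA_0(X_L)$ for all $n$. Thus (b) holds locally on $U_L$. By \eqref{move} it holds near $x_0$. We conclude by compactness of $X(L)$.
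\end{proof}

\subsection{Change of field}
Let $\Z[X(L)]$ be the free abelian group on $X(L)$. The function $\psi_L$ extends uniquely to a homomorphism
$$\psi_L:\Z[X(L)]\times_{CH_0(X_L)}G(L)\to\Af$$
which is the identity on $\Zh$. Lemmas \ref{top} and \ref{extend}(a) give the following property.

\medskip
\noindent$(*)$ \emph{Let $S$ be a smooth $L$-variety, and let $z$ be an integral combination of morphisms $S\to X_L$ whose generic fibres are rationally equivalent to zero. Then $s\mapsto\psi_L(z(s),0)$ is continuous on $S(L)$.}

\begin{lem}\label{marked}
Let $t$ be an $L$-point of a marked family.
\begin{itemize}
\item[(a)] One has $\psi_L(a_i(t),\tilde o)=0$ for all $i$.
\item[(b)] If $z$ is a principal divisor on $C_t$ supported on $L$-points, then $\psi_L(z,0)=0$.
\end{itemize}
\end{lem}

\begin{proof}
Both statements hold when $t$ is good. In general, $t$ becomes a limit of good points once sections are added, by Proposition \ref{dense}(b). This gives (a) by continuity.

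For (b), choose $y_1,\dots,y_g\in C_t(L)$ as in the remark before Lemma \ref{extend}. Extend them, and the points of $z$, to sections over an \'etale neighbourhood of $t$. On a finer neighbourhood there are sections $y_i'$ with $y'_i(t)=y_i(t)$ such that $z+\sum y_i-\sum y'_i$ is principal on every fibre. Apply $(*)$.
\end{proof}

\begin{lem}\label{change}
For $L\subset L'$, the composite of $\psi_{L'}$ with restriction is $[L':L]\psi_L$.
\end{lem}

\begin{proof}
The two homomorphisms agree on $\Zh$. Their difference is therefore given by a continuous function $D:X(L)\to\Af$, extended additively. A marked family over $L$ is also one over $L'$. So by Lemma \ref{marked}, $D$ kills the points $a_i(t)$, and the principal divisors on $C_t$ which are supported on $L$-points.

Let $x$ be an $L$-point of a good curve $C_t$, and extend it to a section near $t$. By Lemma \ref{approx}, there are $t'$ tending to $t$ such that $M[x(t')-a_0(t')]$ is an integral combination of the $s_i(t')$. Then $D(x(t'))=0$. So $D$ vanishes on $U_L$, which is dense.
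\end{proof}

\subsection{Arbitrary rational equivalences}
For a zero-cycle $z$ on $X_{\bar k}$ which is rationally equivalent to zero, put
$$\psi(z)=\psi_L(z,0)/[L:k],$$
with $L$ large. By Lemma \ref{change}, this is independent of $L$. It is additive in $z$.

\begin{lem}\label{all}
One has $\psi(z)=0$ for every such $z$.
\end{lem}

\begin{proof}
A rational function on an integral curve $C_0\subset X_{\bar k}$ is the restriction of a quotient of two sections of a line bundle on $X_{\bar k}$. So it suffices to treat $z=C_0\cdot D-C_0\cdot D'$, where $D$ and $D'$ are linearly equivalent effective divisors which meet $C_0$ properly.

Choose $H_0$ such that $H_0$ and $H_0(C_0)$ are very ample. Choose $C_1\in|H_0^{\otimes2}|$ through $o$, meeting $D$ and $D'$ properly. Both $C_1$ and $C_1+2C_0$ pass through $o$ and belong to admissible linear systems. As $\Af$ is torsion-free, we are reduced to the case $z=C\cdot D-C\cdot D'$, where $H$ is admissible and $C\in|H|$ passes through $o$. The curve $C$ may be singular or non-reduced. Let $L$ be a field of definition of these data.

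Let $S_0\subset|H|$ be the open set of curves which meet $D$ and $D'$ properly, and put $N=H\cdot D$. Intersection with $D$ and $D'$ defines a morphism $S_0\to(\operatorname{Sym}^NX_L)^2$. Let $S_1\to S_0$ be the pullback of $X_L^{2N}$, with its reduced structure. Let $S$ be a resolution of the union of the components of $S_1$ which dominate $S_0$. Then $S\to S_0$ is proper, and $S\to S_1$ is an isomorphism above a dense Zariski open set $S_0'\subset S_0$. Over $S$, the cycle $C_t\cdot D-C_t\cdot D'$ is a combination of morphisms to $X_L$.

By Proposition \ref{dense}(a), $C$ is the limit of a sequence of marked curves in $S_0'(L)$. Let $L'$ contain all extensions of $L$ of degree at most $N$. The sequence lifts to $S(L')$. By properness, a subsequence converges to a point above $C$. At each term of the sequence, $\psi_{L'}(C_t\cdot D-C_t\cdot D',0)=0$ by Lemma \ref{marked}(b). Property $(*)$ over $L'$ gives the result.
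\end{proof}

\begin{prop}\label{retraction}
There are an integer $m\geq1$ and a homomorphism $\Psi:G(k)\to\frac1m\Zh$ which is the identity on $\Zh$.
\end{prop}

\begin{proof}
Let $\gamma\in G(k)$. Choose a zero-cycle $z$ representing its image in $CH_0(X)$, and a field $L$ over which all points of $z$ are rational. Put
$$\Psi(\gamma)=\psi_L(z_L,\gamma_L)/[L:k].$$
By Lemmas \ref{change} and \ref{all}, this is a well-defined homomorphism $G(k)\to\Af$. It is the identity on $\Zh$.

Take $N$ and $\delta$ as in Proposition \ref{degree}, and let $L$ contain all extensions of $k$ of degree at most $\delta$. The function $\psi_L$ is continuous on the compact space $G_X(L)$. So the homomorphism $\psi_L$ takes its values in $\frac1{m'}\Zh$ for some $m'$. For every $\gamma$, the image of $N\gamma$ in $CH_0(X)$ is represented by a cycle whose points are rational over $L$. We may thus take $m=Nm'[L:k]$.
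\end{proof}

\section{The structure of the Albanese kernel}\label{structure}

Say that an abelian group $A$ is \emph{almost uniquely divisible} if $NA$ is uniquely divisible for some $N\ge1$. Equivalently, $A$ is the direct sum of a $\Q$-vector space and a group of finite exponent.

\begin{lem}\label{retract}
Let $u:A\to A'$ and $v:A'\to A$ be homomorphisms such that $vu$ is multiplication by an integer $m\ge1$. If $A'$ is almost uniquely divisible, so is $A$.
\end{lem}

\begin{proof}
Suppose that $NA'$ is uniquely divisible. Then $N$ kills $A'_\tors$, so $mN$ kills $A_\tors$. The group $v(NA')$ is divisible and contains $mNA$, so it equals $mNA$. A divisible group whose torsion has finite exponent is torsion-free.
\end{proof}

The group $T$ is compatible with restriction, norms and correspondences, and it is a birational invariant of surfaces. So the property that $T(X)$ is almost uniquely divisible descends along finite extensions of $k$. It also passes from a surface to any surface which it dominates rationally.

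\subsection{K3 surfaces}

\begin{theo}\label{K3}
If $X$ is a K3 surface, then $T(X)=A_0(X)$ is almost uniquely divisible.
\end{theo}

\begin{proof}
We may assume that the data of Lemma \ref{supply} exist over $k$.

Let $\xi$ be a character of $CH_0(X)_\tors$. By \eqref{coeff}, we may view it as a character of $H_1(X,\Q/\Z)$ which is trivial on $H_1(X)\otimes\Q/\Z$. By Proposition \ref{duality} and passage to the limit, it is given by a class $c\in H^3(X,\Zh(1))$. This class annihilates $H_1(X)$. Proposition \ref{retraction} and Lemma \ref{criterion} show that $\xi$ has finite order.

The compact dual of $CH_0(X)_\tors$ is therefore a torsion group. By Baire's theorem it has finite exponent. Hence so has $CH_0(X)_\tors$.

Next, take $N$, $\delta$ and $L$ as in the proof of Proposition \ref{retraction}. For $z\in A_0(X)$, the class $Nz_L$ is a combination of classes $x-o$ with $x\in X(L)$. Put $N'=NN_L[L:k]$. Lemma \ref{extend}(b) and the norm give $N'A_0(X)\subset nA_0(X)$ for all $n$. Applying this to the integers $nN'$, we see that $N'A_0(X)$ is divisible. Its torsion has finite exponent, so it is uniquely divisible.
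\end{proof}

\subsection{Surfaces of Kodaira dimension at most zero}

\begin{theo}\label{main}
Let $X$ be a smooth, projective, geometrically connected surface of Kodaira dimension at most $0$ over a $p$-adic field. Then $CH_0(X)_\tors$ is finite, and $T(X)$ is the direct sum of a finite group and a uniquely divisible group.
\end{theo}

\begin{proof}
We first show that $T(X)$ is almost uniquely divisible. After a finite extension of $k$, the surface $X$ is birational to the product of a curve and $\P^1$, or it is rationally dominated by a K3 surface or an abelian surface. In the first case $T(X)=0$. By Theorem \ref{K3}, only the case of an abelian surface $X$ remains.

Let $\iota$ be multiplication by $-1$. With rational coefficients, $1-\iota$ is twice the projector onto $h^1(X)\oplus h^3(X)$. The motives $h^1(X)$ and $h^3(X)(1)$ are direct summands of the motive of a curve \cite[\S\S4--5]{Sch}. Hence, for some $N\ge1$, the endomorphism $N(1-\iota)$ of $T(X)$ factors through the Albanese kernel of a curve, which is zero.

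Let $f$ be the degree two map from a blow-up of $X$ to the Kummer surface. Then $Nf^*f_*=N(1+\iota)=2N$ on $T(X)$. Theorem \ref{K3} and Lemma \ref{retract} apply.

So in all cases $T(X)$ is the direct sum of a $\Q$-vector space and a group of finite exponent. The latter is finite by Proposition \ref{duality}. Finally, $CH_0(X)_\tors/T(X)_\tors$ embeds in the finite group $\Alb_X(k)_\tors$.
\end{proof}

\subsection{Remarks and questions}

\begin{rema}
For elliptic curves $E$ and $E'$, the group $T(E\times E')$ is Somekawa's group $K(k;E,E')$ \cite{RS}. Over a $p$-adic field, this group is thus always the direct sum of a finite group and a $\Q$-vector space.
\end{rema}

\begin{rema}
Lemma \ref{approx} needs as many parameters as equations. On a surface of degree at least $5$ in $\P^3$, a high multiple of the hyperplane class has dimension smaller than the genus of its members. The argument does not apply there, in agreement with \cite{AS07}.
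\end{rema}

The proof gives no explicit bound for the torsion.

\begin{qn}
Fix $k$ and an integer $d$. Is the order of $CH_0(X)_\tors$ bounded as $X$ runs through the K3 surfaces over $k$ with a polarization of degree $2d$?
\end{qn}

\end{document}
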